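\documentclass[11pt,letterpaper]{amsart}

\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SO}{SO}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
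\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}

\numberwithin{equation}{section}

\title[Weak approximation on elliptic surfaces]
{Differential Brauer classes and weak approximation on elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\to\Pp^1$ be a nonconstant semistable elliptic surface with a section over $\overline{\Ff}_p$, where $p\geq5$. By work of Valloni, differential Brauer classes on $X$ force its points over function fields to be sparse. We prove that there is no other obstruction: $X$ satisfies weak approximation over the function field of a curve over $\overline{\Ff}_p$ if and only if $\Br^\partial(X)=0$. In that case any finite set of jets on $X$ lies on a single rational curve.

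The result applies to K3 surfaces of finite height, and to surfaces of Kodaira dimension one and arbitrarily large geometric genus, although no rational curve on these surfaces moves.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety in characteristic $p>0$. In \cite{Val1}, Valloni attaches a Brauer class to every global section of $\Omega^1_X/B_{n,X}$. These classes form the differential Brauer group $\Br^\partial(X)\subset\Br(X)[p]$, and they impose differential equations on rational points. For instance, if $X$ is constant over a global function field $K$ and $\Br^\partial(\overline X)\neq0$, then the closure of $X(K)$ in $X(K_v)$ has measure zero for every place $v$. The main examples are the supersingular K3 surfaces. For a K3 surface of finite height the group vanishes. As pointed out in \cite[\S1.1]{Val1}, the function field form of Skorobogatov's conjecture then predicts that rational points are dense in $X(K_v)$ for almost all $v$. One is thus led to ask whether differential Brauer classes are the only reason for rational points to be sparse.

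We show that this is the case for semistable elliptic surfaces, once the constant field is algebraically closed. Throughout, $k=\overline{\Ff}_p$ with $p\geq5$. An \emph{elliptic surface} is a smooth projective surface over $k$ with a relatively minimal elliptic fibration over $\Pp^1$, having a section and a nonconstant $j$-invariant. Let $C/k$ be a smooth projective connected curve and $K=k(C)$. We say that $X$ satisfies weak approximation over $K$ if $X(K)$ is dense in $\prod_{v\in C(k)}X(K_v)$.

\begin{thm}\label{thm main}
Let $X$ be a semistable elliptic surface. The following are equivalent.
\begin{enumerate}
\item $\Br^\partial(X)=0$.
\item $X$ satisfies weak approximation over $k(C)$ for some curve $C$.
\item $X$ satisfies weak approximation over $k(C)$ for every curve $C$.
\end{enumerate}
\end{thm}

The implication $(2)\Rightarrow(1)$ follows quickly from \cite{Val1}. The new part is $(1)\Rightarrow(3)$, which we prove in a form that allows additive fibres.

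\begin{thm}\label{thm general}
Let $X$ be an elliptic surface with a multiplicative fibre, such that $dj\neq0$ and $\Br^\partial(X)=0$. Let $X^\circ\subset X$ be the complement of the additive fibres. Then, for every $K=k(C)$, the closure of $X(K)$ in $\prod_vX(K_v)$ contains $\prod_vX^\circ(\Oo_v)$.
\end{thm}

If $p_g(X)>0$, such a surface has $H^2(X,W\Oo_X)\otimes\Q\neq0$ and is not uniruled. So the usual method, which deforms very free rational curves, is not available. We replace it by an argument in two parts.

The first part is arithmetic. We prove that every $p$-primary element of the Tate--Shafarevich group of $X$ is split by a base change $\Pp^1\to\Pp^1$ (Theorem~\ref{thm arithmetic}). The base changes are built from dihedral Artin--Schreier covers. On such a cover, a cohomology class coming from $X$ is congruent modulo $p$ to a class in the new part of the cohomology. A monodromy calculation shows that Heegner points are dense in this new part as the cover varies.

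The second part is geometric. When we deform a cover of the base, a section of the elliptic surface is obstructed by a point of a formal group. We do not ask this obstruction to vanish, but only to be divisible by $p^n$. Then the section deforms to a $p^n$-covering, which the first part turns back into a section. The hypothesis $\Br^\partial(X)=0$ says exactly that the formal Brauer group is $p$-divisible. This leaves few enough conditions for them to be met by smoothing a comb.

\subsection{Applications}
For a K3 surface, $\Br^\partial(X)=0$ means that the height is finite. Taking $C=\Pp^1$ in the last assertion below, we obtain:

\begin{cor}\label{cor K3}
Let $X/k$ be a K3 surface admitting a semistable elliptic fibration with a section. Then $X$ satisfies weak approximation over $k(C)$ if and only if it has finite height. In that case, given distinct $c_1,\dots,c_s\in k$, arcs $x_1,\dots,x_s\in X(k[[t]])$ and $m\geq1$, there is a morphism $f\colon\Pp^1\to X$ with
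\[
f(c_i+t)\equiv x_i(t)\pmod{t^m}\qquad\text{for all }i.
\]
\end{cor}

In particular, any finite set of points of such a surface lies on one irreducible rational curve. There is no restriction on the Kodaira dimension in Theorem~\ref{thm main}. By Lemma~\ref{lem covers}, applied to a semistable rational elliptic surface, there are semistable elliptic surfaces with $\Br^\partial(X)=0$ of every geometric genus, and all of them satisfy weak approximation. We also get examples in higher dimension.

\begin{cor}\label{cor Hilb}
If $X$ is a semistable elliptic surface with $\Br^\partial(X)=0$, then every Hilbert scheme $X^{[n]}$ satisfies weak approximation over every $k(C)$.
\end{cor}

In terms of a global field $\Ff_q(C)$, our results say that local points are limits of points defined over constant field extensions. The degree of the extension depends on the approximation, and we do not prove density over a fixed global field. Nor do we determine the closure of $X(K)$ when $\Br^\partial(X)\neq0$.

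\subsection{Literature on rational curves over \texorpdfstring{$\overline{\Ff}_p$}{finite fields}}
Bogomolov and Tschinkel \cite{BT} discovered that rational curves can pass through all the $k$-points of a Kummer surface which is not uniruled. Their result concerns points rather than jets. The Tate conjecture over finite fields is used to produce rational curves on K3 surfaces in \cite{BHT,LL}. Over $\mathbb C$, by contrast, a very general elliptic surface with $p_g\geq2$ contains no rational curves besides the zero section and the singular fibres \cite{Ulm2}. On the supersingular side, Valloni \cite{Val2} has recently shown that the Brauer--Manin set of a constant K3 surface in characteristic two can be larger than the closure of its rational points.

Several of our tools have a history. Smoothing combs to prove weak approximation goes back to Koll\'ar--Miyaoka--Mori \cite{KMM} and Hassett--Tschinkel \cite{HT}. Ulmer \cite{Ulm1} used big monodromy to find twists to which a Gross--Zagier formula applies, and ranks in Artin--Schreier covers are studied by Pries and Ulmer \cite{PU}. Splitting Tate--Shafarevich classes by a congruence is the idea of visibility of Cremona and Mazur \cite{CM}. The two deep results that we rely on are Qiu's Gross--Zagier formula \cite{Qiu} and D'Addezio's parabolicity theorem \cite{DA2}.

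\section{Brauer classes and rational base change}

In this section we construct sections of elliptic surfaces after base change by rational curves.

\subsection{Preliminaries}
Let $X\to B\cong\Pp^1$ be an elliptic surface with zero section $O$ and generic fibre $E$. We write $\cN$ for the N\'eron model and $\cW$ for the minimal Weierstrass model. The identity component $\cE$ of $\cN$ is the smooth locus of $\cW$. The line bundle $\fe=\Lie\cE$ has degree $-\chi$, where $\chi=\chi(\Oo_X)>0$. Recall that $H^1(X,\Oo_X)=0$, that $\Pic X$ is torsion-free, and that $\Br(X)$ is the Tate--Shafarevich group of $E$. A place of $B$ is \emph{semistable} if its fibre is smooth or multiplicative. Cohomology with coefficients in $\mu_\ell$ or $\Z_\ell(1)$ is flat cohomology, and the prime $\ell=p$ is always allowed.

Let $\cC\to\Spec R$ be a flat projective family of nodal curves of genus zero over a $k$-algebra $R$. Let $\phi\colon\cC\to B$ be nonconstant on every fibre, and let $D\subset\cC$ be a relative effective Cartier divisor, possibly empty. We omit $\phi^*$ when pulling back $\cE$ or $\fe$. For a nilpotent $R$-algebra $J$, put
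\[
\cG_D(J)=H^1\bigl(\cC,\widehat\cE(\Oo_\cC(-D)\otimes_RJ)\bigr).
\]
The bundle $\fe(-D)$ has no sections on the fibres. By d\'evissage to the case $J^2=0$, this functor is therefore exact and commutes with direct sums. Hence it is a formal Lie group \cite[Chapter~2]{Zin}, with Lie algebra $H^1(\cC,\fe(-D))$, and its formation commutes with base change. For $\cC=B$ and $D=\emptyset$, the Leray spectral sequence identifies it with the formal Brauer group $\widehat{\Br}(X)$ of \cite{AM}.

A formal Lie group over a field has finite height if $[p]$ is an isogeny. This is an open condition in families. Indeed, in coordinates $y$ it says that, for some $i$, the ideal generated by the components of $[p](y)$ and by $(y)^{i+1}$ has colength at most $i$.

\begin{lemma}\label{lem height}
One has $\Br^\partial(X)=0$ if and only if $\widehat{\Br}(X)$ has finite height. Assume that this holds.
\begin{enumerate}
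\item If $X$ is semistable, then $dj\neq0$.
\item If $dj\neq0$, then for every prime $\ell$ the group $H^2(X,\Z_\ell(1))$ is a unimodular lattice and surjects onto $H^2(X,\mu_\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem~2.18]{Val1}, $\Br^\partial(X)=0$ if and only if $h^0(\Omega^1_X/B_{n,X})$ is bounded in $n$. This is equivalent to $h^1(B_{n,X})$ being bounded. Since $B_{n,X}\cong W_n\Oo_X/F$ and $H^1(W_n\Oo_X)=0$, the group $H^1(B_{n,X})$ is the kernel of $F$ on $H^2(W_n\Oo_X)$. It has the same length as the cokernel. So boundedness means that $F$ has cokernel of finite length on $H^2(W\Oo_X)$, which is the Cartier module of $\widehat{\Br}(X)$. This is the finite height condition.

(1) If $dj=0$, then $E\cong E_0^{(p)}$ with $E_0$ semistable, and $\chi=p\chi_0$. Multiplication by $p$ on $\cE$ factors through $\cE_0$. So multiplication by $p$ on $\widehat{\Br}(X)$, which has dimension $\chi-1$, factors through a formal group of smaller dimension $\chi_0-1$. This contradicts finite height.

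(2) For $\ell\neq p$ this is Poincar\'e duality, as $H^1(X,\mu_\ell)=0$. Let $\ell=p$. The Kodaira--Spencer map of $E$ is nonzero, so a global $1$-form on $X$ is the pullback of a rational form on $B$. Restricting to $O$ shows that this form is regular, hence zero. Thus $H^1_{\mathrm{dR}}(X)=0=H^3_{\mathrm{dR}}(X)$. So crystalline cohomology is torsion-free and vanishes in odd degrees. As $H^2(W\Oo_X)$ is finitely generated, $X$ is Hodge--Witt \cite{Nyg}, and $H^i_{\mathrm{crys}}(X)$ is the direct sum of its Hodge--Witt groups, compatibly with Frobenius \cite[IV.4.5]{IR}. The $(1-F)$-sequence for $W\Omega^1_X$ \cite[II.5]{Ill} now gives $H^3(X,\Z_p(1))=0$. It also shows that $H^2(X,\Z_p(1))\otimes W$ is the slope one part of $H^2_{\mathrm{crys}}(X)$ and is a direct summand of this $F$-crystal. The complement has other slopes, so it is orthogonal to this summand. We conclude by Poincar\'e duality.
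\end{proof}

\subsection{Good covers}

\begin{defi}
An elliptic surface is \emph{admissible} if it satisfies the hypotheses of Theorem~\ref{thm general}. A \emph{good cover} of an admissible surface is a separable finite morphism $\phi\colon C\cong\Pp^1\to B$, \'etale above the additive places, such that the minimal model $X_\phi$ of the base change has $\Br^\partial(X_\phi)=0$. If $S$ is a finite set of places, an \emph{$S$-cover} is a good cover together with, for each $v\in S$, a point $c_v$ above $v$ at which $\phi$ is \'etale.
\end{defi}

The models $\cW$ and $\cE$ commute with base change by a good cover. The surface $X_\phi$ is again admissible, and good covers can be composed. For an $S$-cover we identify $v$ with $c_v$, together with their completed local rings. From now on $X$ is admissible.

\begin{lemma}\label{lem tree}
Let $C_0/k$ be a nodal curve of genus zero, $\phi_0\colon C_0\to B$ a nonconstant morphism, and $D$ a reduced divisor in the smooth locus. Suppose that each component is contracted or is a good cover, and that the nodes and $D$ lie above semistable places. Then $\cG_D$ has finite height.
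\end{lemma}

\begin{proof}
By the normalization sequence, $\cG_D$ maps onto the product of the formal Brauer groups attached to the noncontracted components. The kernel is a quotient of the product of the groups $\widehat\cE_c$, where $c$ runs over the nodes and the points of $D$. All these groups have finite height.
\end{proof}

\begin{lemma}\label{lem covers}
\begin{enumerate}
\item Let $u$ be a coordinate on $B$ vanishing at a semistable place $b$, and let $c_1,\dots,c_r\in k$ be distinct. Fix a finite set of places other than $b$. There is a Zariski neighbourhood $V$ of $0\in\A^{r+1}$ such that
\[
u=e_0+\sum_{i=1}^r\frac{e_i}{t-c_i}
\]
is a good cover, \'etale above the fixed set, whenever $e\in V$ and $e_1\cdots e_r\neq0$.
\item Let $u_1,\dots,u_s\in B(k[[t]])$ be centred at semistable places, and let $m\geq1$. There is a good cover with $s$ distinct points at which, in suitable local parameters, it agrees with $u_1,\dots,u_s$ modulo $t^m$.
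\end{enumerate}
\end{lemma}

\begin{proof}
(1) Clearing denominators gives a family of curves in $\Pp^1\times B$ over $\A^{r+1}$. The fibre at $e=0$ consists of a line contracted to $b$ and $r$ copies of $B$. Apply Lemma~\ref{lem tree} and openness.

(2) Suppose first that all the $u_i$ are centred at $b$. Take $r=sm$, and choose distinct $d_1,\dots,d_s\in k$ different from the $c_i$. The linear map sending $e$ to the expansions of $u$ modulo $(t-d_i)^m$ is surjective, and remains so on each coordinate hyperplane. Consider the pairs $(e,\epsilon)$ for which these expansions are $u_i(\epsilon(t-d_i))$. They form an affine bundle over the $\epsilon$-line which contains $(0,0)$, and $\epsilon e_1\cdots e_r$ does not vanish identically on it. By (1), a general such pair gives the required cover, \'etale above any given finite set of other places. We may therefore treat the centres one after another.
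\end{proof}

We can now state the main result of this section.

\begin{thm}\label{thm arithmetic}
Let $X$ be admissible and let $S$ be a finite set of semistable places.
\begin{enumerate}
\item For every $(y_v)\in\prod_{v\in S}\cN_v(k)$ there are an $S$-cover $C\to B$ and a point $P\in E(k(C))$ reducing to $y_v$ at each $c_v$.
\item Every $p$-primary element of the Tate--Shafarevich group of $E$ is split by an $S$-cover.
\end{enumerate}
In both cases the ramification indices above singular fibres can be taken prime to $p$.
\end{thm}

\subsection{Artin--Schreier covers}\label{sec AS}
Pass first to a good double cover which is \'etale above $S$ and above the singular places, and keep one point above each $v\in S$. We may then assume that there are at least two multiplicative places, one of which lies outside $S$. Choose a coordinate $u$ on $B$ vanishing at that place. We arrange that the remaining places which are singular or lie in $S$ have finite coordinates $u_1,\dots,u_h$.

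Let $X'\to\Pp^1_t$ be the elliptic surface obtained by the base change
\[
u=\frac{e\,t^2}{t^2-1}.
\]
This cover is branched at $u=0$ and $u=e$. The points above $u_i$ are $\pm t_i$, where $t_i^2=u_i/(u_i-e)$. As algebraic functions of $e$, the $t_i$ are linearly independent over $k$. By Lemma~\ref{lem covers}(1) we can therefore fix $e\in k$ such that the cover is good, the fibre at $t=\infty$ is smooth, and
\begin{equation}\label{eq indep}
t_1,\dots,t_h\text{ are linearly independent over }\Ff_p.
\end{equation}

For $a\in\Gm$, let $\nu\colon Y_a\to X'$ be the base change to the rational curve
\[
z^p-z=at.
\]
The $Y_a$ form a smooth projective family. Since $1/t=-a\sum_{i\in\Ff_p}1/(z-i)$, Lemma~\ref{lem covers}(1) shows that the cover is good for all but finitely many $a$. The composite cover of $B$ is dihedral of degree $2p$. Its group is generated by
\[
g\colon z\mapsto z+1\qquad\text{and}\qquad\iota\colon(t,z)\mapsto(-t,-z),
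\]
and acts freely on the points above $S$. Fix a finite field $\Ff_q$ over which all these data are defined, and over which $E$ has split reduction at $u=0$.

Fix a prime $\ell$ and a subset $S'\subset S$, consisting of smooth places if $\ell=p$. Let $Z_a\subset Y_a$ be the union of all the fibres above $S'$. Define
\[
M_a=\{x\in H^2(Y_a,Z_a;\Q_\ell(1)) : \iota x=x,\ (1+g+\dots+g^{p-1})x=0\}.
\]
Over a dense open set $T\subset\Gm$, on which we assume the covers good, these spaces form a lisse sheaf $M$. So do the lattices given by integral cohomology.

For $\ell=p$ this requires a comment. The crystalline cohomology of the pair $(Y_a,Z_a)$ comes from the cone of a map between two smooth projective direct images. It therefore defines an overconvergent $F$-isocrystal $M^\dagger$ on $\Gm$ \cite{Car,Laz}. Where the slopes are constant, $M$ corresponds to the unit-root subquotient of $M^\dagger$, the Tate twist being included. The lattices are locally constant after shrinking $T$ \cite{KatS}.

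Let $A\subset M$ be the part spanned by non-identity components of fibres outside $Z_a$. Then $M=A\oplus M'$, where $M'$ is the orthogonal complement, and there is an exact sequence
\[
0\longrightarrow W\longrightarrow M'\longrightarrow H\longrightarrow0.
\]
Here $W$ is a summand of $H^1(Z_a,\Q_\ell(1))$. The space $H$ is a summand of the part of $H^2(Y_a,\Q_\ell(1))$ orthogonal to $O$ and to all fibre components. Both $A$ and $W$ have finite geometric monodromy.

Over $\overline\Q_\ell$ these spaces decompose under $g+g^{-1}$. The summands are indexed by the pairs $\{\psi,\psi^{-1}\}$ of nontrivial characters of $\Ff_p$, and each projects isomorphically to the corresponding $\psi$-eigenspace of $g$. Consider the automorphisms of $M'$ which commute with $g+g^{-1}$, are the identity on $W$, and preserve the intersection form on $H$. Let $\mathbf G$ be the identity component of this algebraic group, so that
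\[
\mathbf G_{\overline\Q_\ell}=\prod_{\{\psi,\psi^{-1}\}}\SO(H_\psi)\ltimes\Hom(H_\psi,W_\psi).
\]

\subsection{Monodromy}

\begin{prop}\label{prop monodromy}
Each $H_\psi$ has odd dimension, and the geometric monodromy group of $M$ contains an open subgroup of $\mathbf G(\Q_\ell)$ acting trivially on $A$.
\end{prop}

\begin{proof}
We show that the identity component of the Zariski closure of the monodromy group is $\mathbf G$. This suffices: the Lie algebra of a compact Zariski dense subgroup contains the derived algebra, and the abelianization of $\mathbf G$ is a vector group. In the first three steps we assume $\ell\neq p$.

\emph{Step 1: a single $H_\psi$.} The sheaf $H_\psi$ is the Fourier transform of the sheaf $R^1$ of the fibration $X'\to\Pp^1_t$. The latter is a tame irreducible middle extension of rank two, lisse at infinity. The local theory of the Fourier transform (\cite{Lau}, \cite[\S\S7.3--7.5]{Kat}) gives the following.
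\begin{itemize}
\item $H_\psi$ is geometrically irreducible.
\item Inertia at $a=0$ acts unipotently and nontrivially.
\item Wild inertia at $a=\infty$ acts through the characters $\cL_{\psi(a\tau)}$, where $\tau$ runs over the singular places of $X'$. The multiplicity is one for a multiplicative place and two for an additive place.
\end{itemize}
The singular places are $0$ and some of the pairs $\pm t_i$. So $N=\dim H_\psi$ is odd.

Let $G$ be the Zariski closure of the monodromy group of $H_\psi$. Let $\mathbf T\subset\SO(H_\psi)$ be the torus acting by mutually inverse scalars on the eigenspaces of each pair $\pm t_i$. By \eqref{eq indep}, the image of wild inertia is $\mathbf T[p]$. As $p\geq5$, distinct weights of $\mathbf T$ on $\End(H_\psi)$ remain distinct on $\mathbf T[p]$. Hence $\mathbf T$ normalizes the reductive group $G^0$. Being connected, it preserves each $G^0$-isotypic component. The affine line has no tame covers, so $G$ is normally generated by inertia at $0$ and wild inertia at $\infty$. Thus $G$ also preserves each isotypic component, and there is only one.

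Write $H_\psi=V_1\otimes V_2$, with $G^0$ acting irreducibly on $V_1$ and trivially on $V_2$. Then $\dim V_1>1$, because $G^0$ contains a nontrivial unipotent element. The second multiplicative place gives an element $\theta=\mathrm{diag}(1,0,\dots,0,-1)$ of $\Lie\mathbf T$. It normalizes $\End(V_1)$, so $\theta=\theta_1\otimes1+1\otimes\theta_2$. If $\dim V_2>1$, comparing eigenvalues forces $N=4$, which is impossible. So $G^0$ is irreducible and orthogonal, hence semisimple, and $\theta\in\Lie G^0$. By Kostant's theorem \cite[Theorem~1.2]{Kat}, an irreducible semisimple Lie algebra containing $\theta$ is $\mathfrak{sl}_N$, $\mathfrak{so}_N$ or $\mathfrak{sp}_N$. Thus $G^0=\SO(H_\psi)$.

\emph{Step 2: independence.} By \eqref{eq indep}, the actions of wild inertia on $H_\psi$ and $H_{\psi'}$ are not isomorphic unless $\psi'=\psi^{\pm1}$. So neither sheaf is a quadratic twist of the other. The group $\SO_N$ is simple and has no outer automorphisms. The Goursat--Ribet lemma now shows that the monodromy of $H$ has identity component $\prod\SO(H_\psi)$.

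\emph{Step 3: the extension.} Geometrically, $W_\psi$ is a direct sum of characters $\cL_{\psi(a\tau)}$ with $\tau$ above $S'$. We claim that none of them is a quotient of $M'_\psi$.

Let $U\subset X'$ be the complement of the fibres above $S'$ and of the fibre at infinity. A superscript $-$ will denote the part on which inversion in the fibres acts by $-1$. The $\psi$-part of the relative cohomology of $(Y_a,Z_a)$ is $H^*_c(U,\cL_{\psi(at)})$. Its minus part is concentrated in degree two, where it forms a lisse sheaf $\mathcal R$ on $\Gm$ having $M'_\psi$ as a direct summand. Ignoring Tate twists, we find
\[
H^2_c(\Gm,\mathcal R\otimes\cL_{\psi(-a\tau)})
=H^4_c(U\times\Gm,\cL_{\psi(a(t-\tau))})^-
=H^3_c(U)^-.
\]
The second equality follows by rescaling $a$ by the unit $t-\tau$ and applying the K\"unneth formula. The last group is dual to $H^1(U)^-$, which is zero because $H^1(U)$ comes from the base. This proves the claim.

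By Step 2, the unipotent radical of the monodromy group has the form $\bigoplus\Hom(H_\psi,W'_\psi)$, for subsheaves $W'_\psi\subset W_\psi$. The sheaf $M'_\psi/W'_\psi$ has reductive monodromy, so it has $W_\psi/W'_\psi$ as a quotient. The claim gives $W'_\psi=W_\psi$. This settles the case $\ell\neq p$.

\emph{Step 4: the case $\ell=p$.} Let $H^\dagger$, $W^\dagger$ and $\mathbf G^\dagger$ be defined from $M^\dagger$ as above. The pure isocrystal $H^\dagger$ is compatible with its $\ell$-adic analogues \cite{KM}. The identity components of the geometric monodromy groups of pure compatible objects have the same dimension \cite{DA1}. So the conclusion of Step 2 holds for $H^\dagger$. Step 3 uses only the Leray spectral sequence, the K\"unneth formula and duality. It applies without change to $p$-adic coefficients \cite[\S1]{Abe}, with $\cL_\psi$ the Dwork isocrystal. Hence the monodromy group of $M^\dagger$ has identity component $\mathbf G^\dagger$.

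We now apply \cite[Theorem~1.1.1]{DA2}. It says that, for an overconvergent $F$-isocrystal with constant slopes, not necessarily semisimple, the monodromy group of the underlying convergent isocrystal is the stabilizer of the slope filtration in the overconvergent monodromy group. At a geometric point, $H_\psi$ is the slope zero summand of $H^\dagger_\psi$. The other slopes occur in dual pairs, so $H_\psi$ is nondegenerate of odd dimension. Extending by the identity on the other slopes embeds $\mathbf G$ in $\mathbf G^\dagger$, and its image stabilizes the slope filtration. The monodromy group of the unit-root subquotient therefore contains $\mathbf G$. By \cite[Proposition~3.7]{Cre}, that group is the Zariski closure of the geometric monodromy group of the sheaf $M$.
\end{proof}

\subsection{Heegner points}
We use the following consequence of \cite[Theorem~1.2.1]{Qiu} and the Tunnell--Saito theorem.

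\begin{thm}[Qiu]\label{thm Qiu}
Let $F/F_0$ be a separable quadratic extension of global function fields. Let $E/F_0$ be an elliptic curve with split multiplicative reduction at a place $v_0$ which does not split in $F$. Let $\xi$ be a Hecke character of $F$ of finite order, trivial on the ideles of $F_0$ and at the place above $v_0$. If $L(E/F,\xi,s)$ has a simple zero at $s=1$, then the $\xi$-part of $E(F^{\mathrm{ab}})\otimes\mathbb C$ is nonzero.
\end{thm}

Let $L$ be a line bundle on $Y_a$ of degree zero on each component of $Z_a$. Since $k=\overline\Ff_p$, some power of $L$ is trivial on $Z_a$, and a trivialization is unique up to roots of unity. So $L$ has a well-defined class $c(L)\in H^2(Y_a,Z_a;\Q_\ell(1))$. We call the rational multiples of such classes \emph{algebraic}. The next result is an arithmetic analogue of the density of Noether--Lefschetz loci.

\begin{prop}\label{prop density}
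Let $a_0\in T(k)$ and let $\Omega\subset M_{a_0}$ be a nonempty open set. There are $a\in T(k)$ and an \'etale path from $a_0$ to $a$ in $T_k$ such that the transport of $\Omega$ contains an algebraic class.
\end{prop}

\begin{proof}
Choose $s=s_A+s'\in\Omega$ such that the image of $s'$ in each $H_\psi$ is not isotropic. Choose a splitting $M'=W\oplus H$ at $a_0$, stable under $g+g^{-1}$, with $s'\in H$.

Let $\Gamma$ be the arithmetic monodromy group. A sufficiently divisible power of an element of degree one is close to the identity and trivial on $A$. It has no eigenvalue $1$ on $W$, because $W$ has negative weights. By Proposition~\ref{prop monodromy}, we can correct it by a small element of $\mathbf G(\Q_\ell)$ to obtain an element of $\Gamma$ acting as before on $W$, and as the identity on $A\oplus H$. The orthogonal complement of $s'_\psi$ in $H_\psi$ has even dimension. So a further small correction gives $\gamma\in\Gamma$ which fixes $s$ and has $1$ as a simple eigenvalue on each $H_\psi$.

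Every element of $\Gamma$ near $\gamma$ acts on $H_\psi$ through an odd special orthogonal group. It therefore also has $1$ as a simple eigenvalue there. Its fixed space in $M$ is close to that of $\gamma$, and so meets $\Omega$. By Chebotarev's theorem, one such element is the Frobenius of a point $a$, transported along a suitable path.

Put $F_0=\Ff_q(a)(u)$ and $F=\Ff_q(a)(t)$. Let $\xi$ be a nontrivial character of the extension $z^p-z=at$ of $F$. It is dihedral of odd order, hence trivial on the ideles of $F_0$, and it is trivial at $t=0$. The function $L(E/F,\xi,s)$ is given by the characteristic polynomial of Frobenius on one of the $H_\psi$, or on $H^\dagger_\psi$ if $\ell=p$. In the latter case the nonzero slopes contribute no eigenvalue $1$. So this $L$-function has a simple zero. By Theorem~\ref{thm Qiu}, with $v_0$ the place $u=0$, the fixed line of each $H_\psi$ lies in the span of the classes of sections.

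The space $A$ is spanned by algebraic classes, and $W$ has no fixed vector. So the whole fixed space in $M_a$ is spanned over $\Q_\ell$ by algebraic classes. These are dense in it, and one of them lies in $\Omega$.
\end{proof}

\subsection{Proof of Theorem \ref{thm arithmetic}}
Write $Y=Y_{a_0}$. The quotient of $H^2(Y_a,\Z_\ell(1))$ by $\NS(Y_a)\otimes\Z_\ell$ is torsion-free. So an algebraic class with integral image in $H^2(Y_a)$ has a multiple, prime to $\ell$, which is the class of a line bundle. We shall apply the construction of Section~\ref{sec AS} several times in succession. Its ramification indices above singular fibres are powers of $2$, which gives the last assertion of the theorem.

\begin{proof}[Proof of (2)]
By induction on the order, it is enough to split $\alpha\in\Br(X)[p]$. Take $\ell=p$ and $S'=\emptyset$. Let $\Lambda'$ and $\Lambda$ be the orthogonal complements of $O$ and a fibre in $H^2(X',\Z_p(1))$ and $H^2(Y,\Z_p(1))$. By Lemma~\ref{lem height}, they are unimodular, and $\alpha$ lifts to a class whose pullback is an $\iota$-invariant element $s\in\Lambda'$.

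We claim that $\nu^*\colon\Lambda'/p\to\Lambda/p$ is injective. Remove the fibres at $t=\infty$. This gives an \'etale Galois cover $Y^*\to X'^*$. Units on $Y^*$ are constant and $\Pic Y^*$ is torsion-free, so $H^0(Y^*,\mu_p)=H^1(Y^*,\mu_p)=0$. By Hochschild--Serre, $H^2(X'^*,\mu_p)$ injects into $H^2(Y^*,\mu_p)$. By the Kummer sequence, the kernel of $H^2(X',\mu_p)\to H^2(X'^*,\mu_p)$ is generated by the class of a fibre. This proves the claim.

Thus $\nu^*\Lambda'$ is a direct summand of $\Lambda$. So there is $s_1\in\Lambda$ with $s_1\cdot\nu^*x=s\cdot x$ for all $x\in\Lambda'$. Then $\nu^*s-ps_1$ is orthogonal to all classes coming from $X'$, and is therefore killed by $1+g+\dots+g^{p-1}$. Averaging under $\iota$ shows that the open set
\[
\Omega=M_{a_0}\cap\bigl(\nu^*s+pH^2(Y,\Z_p(1))\bigr)
\]
is nonempty. The class $\nu^*s$ is constant over $T$. By Proposition~\ref{prop density}, on some $Y_a$ it is congruent modulo $p$ to the class of a line bundle. Hence $\alpha$ vanishes on $Y_a$.
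\end{proof}

\begin{proof}[Proof of (1)]
The groups $\cN_v(k)$ are torsion, and sections persist under further covers. So we may work with one prime $\ell$ at a time, treating first the component groups and then the identity components. Unwanted contributions prime to $\ell$ are removed by multiplying the section by an integer. Choose a point $c_v$ above each $v\in S$.

\emph{Component groups.} Take $S'=\emptyset$. Let $\Sigma$ consist of the points $c_v$, $g^{-1}c_v$, $\iota c_v$ and $g^{-1}\iota c_v$, for $v\in S$. Let $\Delta\subset\NS(Y)$ be spanned by the non-identity components above $\Sigma$. We claim that $\Delta$ is primitive.

An element of its saturation defines a torsion section which meets the identity component at all places outside $\Sigma$. The order of this section is prime to $p$, since $dj\neq0$. Its field of definition is thus unramified at the smooth place $u=e$, where our cover is totally ramified. So the section comes from $X$. Every place of $B$ has a preimage outside $\Sigma$, so it is a section of $\cE$. A nonzero section of $\cE$ has height at least $2\chi$, so this one is zero. The element therefore lies in the lattice spanned by $O$ and the fibre components, of which $\Delta$ is a summand. This proves the claim.

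By unimodularity, $H^2(Y,\Z_\ell(1))\to\Hom(\Delta,\Z_\ell)$ is surjective. The component group of a fibre is the discriminant group of its lattice of non-identity components. Choose $s_1\in H^2(Y,\Z_\ell(1))$ giving the desired $\ell$-primary component at each $c_v$, and the trivial component at the other points of $\Sigma$. Then $(1+\iota)(1-g)s_1$ lies in $M_{a_0}$ and gives the desired components at the $c_v$. Apply Proposition~\ref{prop density} to a small neighbourhood of this class.

\emph{Identity components.} Let $y\in\prod_{v\in S}\cE_v(k)$ be $\ell$-primary. Take $S'=S$ if $\ell\neq p$. If $\ell=p$, let $S'$ consist of the smooth places in $S$; at the other places $y_v=0$. Writing $Z=Z_{a_0}$, we have
\[
H^1(Z,\Q_\ell(1))/H^1(Z,\Z_\ell(1))=\Pic^0(Z)[\ell^\infty].
\]
Suppose that $c(L)$ is the sum of an integral relative class and an element $w\in H^1(Z,\Q_\ell(1))$. Then, by the Kummer sequence, the image of $w$ in $\Pic^0(Z)[\ell^\infty]$ is the $\ell$-primary part of $L|_Z$, up to a universal sign.

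Lift $y$ to a class $w_0\in H^1(Z,\Q_\ell(1))$ supported on the fibres at the $c_v$. Put $w=(1+\iota)(1-g)w_0\in W$; it agrees with $w_0$ on those fibres. Apply Proposition~\ref{prop density} to a small neighbourhood of $w$. After multiplication by an integer prime to $\ell$, we obtain a line bundle, and hence a section, whose reduction at $c_v$ has $\ell$-primary part $y_v$ for $v\in S'$. Its class in $H^2(Y_a,\Z_\ell(1))$ is divisible by a high power of $\ell$. So it contributes nothing to the $\ell$-primary component groups at the remaining places.
\end{proof}

\section{Weak approximation}

Theorem~\ref{thm arithmetic}(1) provides rational curves through given points. We now use part (2) to control their jets. The surface $X$ is still admissible.

\subsection{Coverings}
Let $C\to B$ be a morphism. A \emph{$p^n$-covering} over $C$ consists of a flat projective family $\cP\to C$ of geometrically integral curves of arithmetic genus one, an isomorphism $\Pic^0_{\cP/C}\cong\cE$, and a line bundle $L$ on $\cP$ of relative degree $p^n$. The smooth locus $\cP^{\mathrm{sm}}$ is an $\cE$-torsor. The map
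\[
\rho\colon\cP^{\mathrm{sm}}\longrightarrow\cE,\qquad Q\longmapsto\Oo(p^nQ)\otimes L^{-1},
\]
satisfies $\rho(Q+y)=\rho(Q)+p^ny$.

\begin{lemma}\label{lem covering}
Let $\phi\colon C\to B$ be a good cover, $S\subset C$ a finite set of semistable places, and $D=m\sum_{v\in S}v$. Suppose that $p^n\geq m$, and that $p^n$ kills the $p$-primary parts of the component groups of $X_\phi$. Let $\cP$ be a $p^n$-covering over $C$, and let $d\in\cP^{\mathrm{sm}}(D)$. Then there are an $S$-cover $C_1\to C$ and a point $P\in E(k(C_1))$ with $P|_D=\rho(d)$. Moreover, a multiple of $P$ prime to $p$ is a section of $\cE$.
\end{lemma}

\begin{proof}
The generic fibre of $\cP$ is everywhere locally trivial, and its class is killed by $p^n$. By Theorem~\ref{thm arithmetic}(2), it acquires a point $Q$ on an $S$-cover. Lift $d$ to points $d_v\in\cP^{\mathrm{sm}}(\Oo_v)$. By Theorem~\ref{thm arithmetic}(1), after a further $S$-cover we can translate $Q$ by a section so that $Q-d_v\in\widehat\cE(\fm_v)$ for all $v\in S$. Put $P=\rho(Q)$. Then
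\[
P-\rho(d_v)\in p^n\widehat\cE(\fm_v)\subset\widehat\cE(\fm_v^{p^n}),
\]
so $P|_D=\rho(d)$.

At any place $w$ of $C_1$, comparing $Q$ with an integral point of $\cP^{\mathrm{sm}}$ shows that $P\in\cE(\Oo_w)+p^n\cN(\Oo_w)$. Our covers do not change the $p$-primary parts of the component groups. This gives the last assertion.
\end{proof}

\subsection{Deforming a section to a covering}\label{sec deformation}
Let $\phi_0\colon C_0\to B$ be as in Lemma~\ref{lem tree}. Let $p_1,\dots,p_s$ be distinct smooth points of $C_0$ above semistable places, and let $C'$ be the union of the components containing them. We assume that $C'$ contains every contracted component. Suppose that we are given
\begin{itemize}
\item a deformation $(\cC,\phi,p_i)$ over $R=k[[e_1,\dots,e_r]]$;
\item a section $x\in\cE(D)$, where $D=m\sum p_i\subset\cC$;
\item a section $P_0\in\cE(C_0)$ which agrees with $x$ on $D\cap C_0$.
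\end{itemize}
The local lifts of $P_0$ which restrict to $x$ on $D$ form a torsor, with a class $o\in\cG_D(\fm_R)$. Differentiating $o$ and restricting to $C'$ gives a linear map
\[
\lambda\colon k^r\longrightarrow H^1(C_0,\fe(-D))\longrightarrow H^1(C',\fe(-D)).
\]

\begin{prop}\label{prop deform}
Let $\mathfrak F\subset\fm_R\setminus\fm_R^2$ be a nonempty finite set. Suppose that $\lambda$ is surjective on the hyperplane $\ker(df)$ for every $f\in\mathfrak F$. Then for every $n$ there is a local homomorphism $R\to k[[\epsilon]]$, killing no element of $\mathfrak F$, with the following property: over $\cC_{k[[\epsilon]]}$ there are a $p^n$-covering $\cP$ and a point $d\in\cP^{\mathrm{sm}}(D)$ such that $\rho(d)=x$.
\end{prop}

\begin{proof}
Let $\cG_0$ be the special fibre of $\cG_D$. Let $\mathcal I\subset\cG_0$ be the image of $[p^n]$. It is a smooth formal subgroup, say of codimension $\delta$, and then $\ker[p^n]$ has dimension $\delta$.

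Let $C''$ be the union of the components not in $C'$. By Lemma~\ref{lem tree}, the formal group attached to $C''$ and the divisor $C'\cap C''$ has finite height. So its map to $\cG_0$ factors through $\mathcal I$. On Lie algebras, the image of this map is the kernel of restriction to $C'$. Hence the derivative of $o$ maps each $\ker(df)$ onto $\Lie\cG_0/\Lie\mathcal I$.

Choose coordinates $y=(y_1,\dots,y_h)$ on $\cG_D$ such that $\mathcal I$ is defined in $\cG_0$ by $y_1=\dots=y_\delta=0$. Let $V\subset\Spec k[[e,y]]$ be defined by the $h$ equations
\begin{equation}\label{eq divisible}
[p^n](y)=o(e).
\end{equation}
Then $\dim V\geq r$. We claim that $\dim(V\cap\{f=0\})\leq r-1$ for each $f\in\mathfrak F$.

By the previous paragraph, the components $o_1,\dots,o_\delta$ extend to a regular system of parameters of $R/(f)$. Set the other $r-1-\delta$ parameters equal to zero. The first $\delta$ components of $[p^n](y)$ vanish for $e=0$ and for $y=0$, so they lie in the product ideal $(e)(y)$. By Nakayama's lemma, the first $\delta$ equations of \eqref{eq divisible} now force $e=0$. What remains is $\ker[p^n]\subset\cG_0$, of dimension $\delta$. This proves the claim. Consequently $V$ has a $k[[\epsilon]]$-point, centred at the origin, on which no $f\in\mathfrak F$ vanishes.

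Work over this point, and cover $C_0$ by two affine opens $U_1,U_2$. Equation \eqref{eq divisible} gives formal lifts $P_i$ of $P_0$ over $U_i$, restricting to $x$ on $D$, such that
\[
P_1-P_2=p^ny_{12}.
\]
Here $y_{12}$ is a section of $\widehat\cE$ on the overlap which vanishes on $C_0$ and on $D$. Glue the formal schemes $\cW|_{U_1}$ and $\cW|_{U_2}$ by translation by $y_{12}$. The line bundles $\Oo((p^n+1)O-P_i)$ then differ on the overlap by a line bundle from the base. That bundle is trivial modulo $\epsilon$, hence trivial because the overlap is affine. So they glue to a relatively ample bundle $L$, for which $\rho(Q)=p^nQ+P_i$ over $U_i$. The zero sections over $D$ glue to a point $d$ with $\rho(d)=x$.

By Grothendieck's existence theorem these data are algebraic. So is the identification of $\Pic^0$ with $\cE$, because it extends to a formal isomorphism between the compactified Jacobian \cite{AK} and $\cW$, which are both projective.
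\end{proof}

\begin{rmk}\label{rmk spread}
In the applications $\phi(p_i)$ is constant. Moreover, away from the zeros of $\mathfrak F$, the family is smooth and $\phi$ is \'etale at the $p_i$. Over $k((\epsilon))$ the cover is then \'etale above the additive places and has a formal Brauer group of finite height, by Lemma~\ref{lem tree} and openness. Spread the data out over a finitely generated $k$-algebra and specialize to a general $k$-point. We obtain a good cover over $k$, \'etale at the $p_i$, carrying a $p^n$-covering and a point $d$. Its degree is independent of $n$, so Lemma~\ref{lem covering} applies if $n$ is large.
\end{rmk}

We shall use the following deformations. Suppose that, by deforming $(C_0,\phi_0,p_i)$ without smoothing any node, the points $\phi_0(p_i)$ can be moved independently. Since $H^1(C_0,\phi_0^*T_B)=0$, deformations are unobstructed and the nodes can be smoothed independently. Hence there is a deformation with one parameter $e_i$ for each node, in which the $i$-th node has equation $\xi_i\eta_i=e_i$ and the images of the marked points are constant. We call it a \emph{standard smoothing}.

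\subsection{Teeth}
Let $b$ be a semistable place. Choose a local coordinate $u$ at $b$, and a parameter $w$ of $\widehat\cE$ near $b$.

\begin{defi}
A \emph{tooth} at $b$ is a $\{b\}$-cover $C\to B$ together with a section $P\in\cE(C)$ vanishing at $c_b$. Near $c_b$ we have $w(P)=\sigma u+\cdots$, and we call $\sigma$ the \emph{slope} of the tooth.
\end{defi}

The identity cover with the zero section is a tooth of slope zero. Suppose that a tooth is attached to $C'$ at a node $\xi\eta=e$, with $\eta=u$ on the tooth, and that $P_0=0$ on $C'$. Near the node $P_0$ is given by $w=\sigma\eta+\cdots$, and the same formula defines a local lift. On the branch belonging to $C'$, this lift is
\begin{equation}\label{eq node}
w=\sigma e/\xi\pmod{e^2}.
\end{equation}
This formula will allow us to compute $\lambda$.

\begin{lemma}\label{lem teeth}
At every semistable place $b$ there is a tooth of nonzero slope.
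\end{lemma}

\begin{proof}
Suppose first that the fibre at $b$ is smooth and ordinary, and that $dj(b)\neq0$. This excludes only finitely many places. The Serre--Tate parameter is then nontrivial modulo $u^2$. So if a local section reduces to a point of order $p$, its $p$-th multiple has nonzero slope. Let $n\geq1$ be such that $p^n$ kills the $p$-primary parts of the component groups. By Theorem~\ref{thm arithmetic}(1), there is a $\{b\}$-cover with a section $P$ reducing at $c_b$ to a point of order $p^n$. A suitable multiple of $p^nP$, prime to $p$, is then a section of $\cE$ with nonzero slope.

Now let $b$ be arbitrary. Form $C_0$ by attaching teeth of nonzero slope to $C'=B$ at $r=\chi+2$ distinct points $c_i\neq b$. Mark the point $b$, take $m=2$, and let $P_0$ be zero on $C'$. Choose a standard smoothing and adjoin one more parameter $e_0$. Define $x$ by $w=e_0\,\phi^*u$, and put $\mathfrak F=\{e_0,\dots,e_r\}$.

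By \eqref{eq node}, for $i\geq1$ the map $\lambda$ sends the $i$-th basis vector to the class of a simple pole at $c_i$ in $H^1(B,\fe(-2b))$. Any $\chi+1$ of these classes span, because $H^1(\Pp^1,\Oo(-1))=0$. So Proposition~\ref{prop deform} applies. Remark~\ref{rmk spread} and Lemma~\ref{lem covering} then give a section which vanishes at the marked point, and whose slope is a nonzero specialization of $e_0$. A multiple prime to $p$ is the required tooth.
\end{proof}

\begin{prop}\label{prop jets}
Let $S$ be a finite set of semistable places, let $x_b\in\widehat\cE(\fm_b)$ for $b\in S$, and let $m\geq2$. There are an $S$-cover $C\to B$ and a point $P\in E(k(C))$ with $P\equiv x_b\pmod{\fm_b^m}$ for all $b\in S$.
\end{prop}

\begin{proof}
Start with a copy of $B$. At each $b\in S$ attach a line $C_b$, contracted to $b$, with a coordinate $t$ and the marked point $p_b=\{t=0\}$. To $C_b$ attach $m$ teeth of slope zero and $m$ copies of a tooth of nonzero slope, given by Lemma~\ref{lem teeth}. Let the nodes on $C_b$ be at $t=c_i\in k^\times$, with slopes $\sigma_i$; the node on the original copy of $B$ has slope zero. This defines $C_0$, with $C'=\bigsqcup C_b$. Let $P_0$ be the given section on each tooth, and zero elsewhere.

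The lines $C_b$, with their teeth, can be slid independently along $B$. So a standard smoothing exists. Define $x=x_b\circ\phi$ on $m\,p_b$. It vanishes on the special fibre, as does $P_0$ on $C_b$.

We compute to first order on $C_b$, scaling the parameters so that $\xi_i=t-c_i+\cdots$. The function $\phi^*u$ vanishes at $t=0$ and has polar part $e_i/(t-c_i)$ at $c_i$. Therefore
\[
\phi^*u\equiv\sum_ie_i\varphi_i\pmod{\fm_R^2},\qquad
\varphi_i=\frac1{t-c_i}+\frac1{c_i}=-\sum_{l\geq1}\frac{t^l}{c_i^{l+1}}.
\]
In particular, the derivative $f_b\in R$ of $\phi^*u$ at $p_b$ has linear part $-\sum e_i/c_i^2$. Write $w(x_b)=\kappa u+\cdots$. Then $x$ is given to first order by $w=\kappa\sum e_i\varphi_i$. By \eqref{eq node}, the lifts at the nodes have the same polar parts as $\sum\sigma_ie_i\varphi_i$. Identify $H^1(C_b,\fe(-m\,p_b))$ with $t\,k[t]/t^m$. Up to sign, the component of $\lambda$ at $b$ is then
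\[
\lambda_b(e)=\sum_i(\sigma_i-\kappa)\,e_i\,\varphi_i\pmod{t^m},
\]
where the sum runs over the nodes on $C_b$.

Let $\mathfrak F$ consist of all the $e_i$ and all the $f_b$. One of the two slopes, say $\sigma$, differs from $\kappa$; call the other $\sigma'$. By the Vandermonde determinant, any $m-1$ of the $\varphi_i$ form a basis of $t\,k[t]/t^m$. There are at least $m$ nodes of slope $\sigma$, so $\lambda$ is surjective on each hyperplane $e_i=0$.

To see that $\lambda$ is surjective on $\ker(df_b)$, it suffices to find $e\in\ker\lambda$ with $df_b(e)\neq0$. Put $e_l=1$ at one node of slope $\sigma'$, and solve $\lambda_b(e)=0$ using only the nodes of slope $\sigma$. The coefficient of $t$ in this equation gives
\[
\sum_i\frac{e_i}{c_i^2}=\frac1{c_l^2}\Bigl(1-\frac{\sigma'-\kappa}{\sigma-\kappa}\Bigr)\neq0.
\]
So Proposition~\ref{prop deform} applies. We conclude by Remark~\ref{rmk spread} and Lemma~\ref{lem covering}.
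\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm general}]
Let $x_1,\dots,x_s\in X^\circ(k[[t]])$. It is enough to find a morphism $\Pp^1\to X$ which approximates these arcs at $s$ distinct points, in suitable local parameters. Indeed, we can then compose it with a rational function on $C$ having prescribed expansions at the given places.

After a small perturbation, the generic point of each $x_i$ lies in the generic fibre of $X\to B$. The map $X(k((t)))\to B(k((t)))$ is then open at $x_i$. By Lemma~\ref{lem covers}(2), after another small perturbation, the images of the $x_i$ in $B$ are the expansions of a good cover $\phi$ at distinct points. Replace $X$ by $X_\phi$. The arcs become points $x_b\in\cN(\Oo_b)$, for $b$ in a finite set $S$ of semistable places.

By Theorem~\ref{thm arithmetic}(1), after passing to an $S$-cover and subtracting a section, we may assume that $x_b\in\widehat\cE(\fm_b)$. Proposition~\ref{prop jets} now gives a point of $E$ over a rational function field which approximates the $x_b$ to any order.
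\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
A semistable elliptic surface has a multiplicative fibre, since $j$ has a pole. So $(1)\Rightarrow(3)$ follows from Lemma~\ref{lem height}(1) and Theorem~\ref{thm general}. The implication $(3)\Rightarrow(2)$ is trivial.

Suppose that $\Br^\partial(X)\neq0$, and choose a nonzero $\omega\in H^0(X,\Omega^1_X/B_{n,X})$ with $n\geq1$. Write $\mathsf C$ for the Cartier operator. By \cite[Proposition~3.10]{Val1}, applied over a finite field of definition, there is an arc $x$ with $\mathsf C^n(x^*\omega)\neq0$. Let $C$ have genus $g_C$. Replacing $x(t)$ by $x(t^l)$, with $l$ large and prime to $p$, we may assume that this nonzero form vanishes to order greater than $2g_C-2$. The same then holds for all arcs near $x$. But for a morphism $f\colon C\to X$, the form $\mathsf C^n(f^*\omega)$ is regular on $C$. It is therefore zero or has only $2g_C-2$ zeros. So $x$ is not a limit of points of $X(k(C))$, which proves $(2)\Rightarrow(1)$.
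\end{proof}

Corollary~\ref{cor K3} follows from Theorem~\ref{thm main} and Lemma~\ref{lem height}.

\begin{proof}[Proof of Corollary \ref{cor Hilb}]
Take local points of $X^{[n]}$ at finitely many places $v$ of $K=k(C)$. After a small perturbation they correspond to \'etale subschemes of $X_{K_v}$. So they are given by points $x_v\in X(L_v)$, where $L_v$ is an \'etale $K_v$-algebra of degree $n$. By Krasner's lemma there is an \'etale $K$-algebra $L$ with $L\otimes_KK_v\cong L_v$ at these places. Apply Theorem~\ref{thm main} to each factor of $L$. This gives a point of $X(L)$ close to the $x_v$, and hence a point of $X^{[n]}(K)$ close to the given ones.
\end{proof}

\begin{thebibliography}{KMM}

\bibitem[Abe]{Abe} T.~Abe, \emph{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem[AK]{AK} A.~Altman and S.~Kleiman, \emph{Compactifying the Picard scheme}, Adv. Math. \textbf{35} (1980).

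\bibitem[AM]{AM} M.~Artin and B.~Mazur, \emph{Formal groups arising from algebraic varieties}, Ann. Sci. \'Ecole Norm. Sup. \textbf{10} (1977).

\bibitem[BHT]{BHT} F.~Bogomolov, B.~Hassett and Y.~Tschinkel, \emph{Constructing rational curves on K3 surfaces}, Duke Math. J. \textbf{157} (2011).

\bibitem[BT]{BT} F.~Bogomolov and Y.~Tschinkel, \emph{Rational curves and points on K3 surfaces}, Amer. J. Math. \textbf{127} (2005).

\bibitem[Car]{Car} D.~Caro, \emph{Sur la pr\'eservation de la surconvergence par l'image directe d'un morphisme propre et lisse}, Ann. Sci. \'Ecole Norm. Sup. \textbf{48} (2015).

\bibitem[CM]{CM} J.~Cremona and B.~Mazur, \emph{Visualizing elements in the Shafarevich--Tate group}, Experiment. Math. \textbf{9} (2000).

\bibitem[Cre]{Cre} R.~Crew, \emph{$F$-isocrystals and their monodromy groups}, Ann. Sci. \'Ecole Norm. Sup. \textbf{25} (1992).

\bibitem[DA1]{DA1} M.~D'Addezio, \emph{The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. \textbf{26} (2020).

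\bibitem[DA2]{DA2} M.~D'Addezio, \emph{Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. \textbf{198} (2023).

\bibitem[HT]{HT} B.~Hassett and Y.~Tschinkel, \emph{Weak approximation over function fields}, Invent. Math. \textbf{163} (2006).

\bibitem[Ill]{Ill} L.~Illusie, \emph{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ecole Norm. Sup. \textbf{12} (1979).

\bibitem[IR]{IR} L.~Illusie and M.~Raynaud, \emph{Les suites spectrales associ\'ees au complexe de de Rham--Witt}, Publ. Math. IH\'ES \textbf{57} (1983).

\bibitem[Ka1]{KatS} N.~Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque \textbf{63} (1979).

\bibitem[Ka2]{Kat} N.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, Princeton, 1990.

\bibitem[KM]{KM} N.~Katz and W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. \textbf{23} (1974).

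\bibitem[KMM]{KMM} J.~Koll\'ar, Y.~Miyaoka and S.~Mori, \emph{Rationally connected varieties}, J. Algebraic Geom. \textbf{1} (1992).

\bibitem[Lau]{Lau} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES \textbf{65} (1987).

\bibitem[Laz]{Laz} C.~Lazda, \emph{Incarnations of Berthelot's conjecture}, J. Number Theory \textbf{166} (2016).

\bibitem[LL]{LL} J.~Li and C.~Liedtke, \emph{Rational curves on K3 surfaces}, Invent. Math. \textbf{188} (2012).

\bibitem[Nyg]{Nyg} N.~Nygaard, \emph{Closedness of regular $1$-forms on algebraic surfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{12} (1979).

\bibitem[PU]{PU} R.~Pries and D.~Ulmer, \emph{Arithmetic of abelian varieties in Artin--Schreier extensions}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem[Qiu]{Qiu} C.~Qiu, \emph{The Gross--Zagier--Zhang formula over function fields}, Math. Ann. \textbf{384} (2022); arXiv:1903.02092.

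\bibitem[Ul1]{Ulm1} D.~Ulmer, \emph{Geometric non-vanishing}, Invent. Math. \textbf{159} (2005).

\bibitem[Ul2]{Ulm2} D.~Ulmer, \emph{Rational curves on elliptic surfaces}, J. Algebraic Geom. \textbf{26} (2017).

\bibitem[Va1]{Val1} D.~Valloni, \emph{Differential forms and Brauer classes in positive characteristic}, arXiv:2412.01785.

\bibitem[Va2]{Val2} D.~Valloni, \emph{The Brauer--Manin obstruction to weak approximation on a constant K3 surface}, arXiv:2611.33908.

\bibitem[Zin]{Zin} T.~Zink, \emph{Cartiertheorie kommutativer formaler Gruppen}, Teubner, Leipzig, 1984.

\end{thebibliography}

\end{document}
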